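\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\sm}{\setminus}
\newcommand{\ks}{\kappa^*}

\title{Minimizing a symmetric submodular function exactly\\ with an almost-linear number of queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that finds an exact nontrivial minimizer of a symmetric submodular function on $n$ elements, with polynomially bounded integer values, using $n^{1+o(1)}$ value queries. The best previous bound was $\tO(n^2)$, and $\Omega(n)$ queries are necessary.
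\end{abstract}

\section{Introduction}

A set function $f$ on an $n$-element set $V$ is \emph{symmetric submodular} if $f(X)=f(V\sm X)$ and $f(X)+f(Y)\ge f(X\cup Y)+f(X\cap Y)$ for all $X,Y$. Examples include cut functions of graphs and hypergraphs, connectivity functions of matroids, and cut-rank. We are given an oracle for the values of $f$. We want a \emph{minimizer}, meaning a set other than $\emptyset$ and $V$ of least value.

Rubinstein, Schramm and Weinberg \cite{RSW} showed that $\tO(n)$ queries suffice for the cut function of a simple graph. They asked whether such ideas reach broader classes of submodular functions. We determine the exponent for the whole symmetric class, for polynomially bounded integer values.

\subsubsection*{The known bounds}
Queyranne's algorithm \cite{Que} makes $O(n^3)$ queries. Isolating cuts \cite{LP,CQ}, combined with a general submodular minimizer \cite{LSW,Jia}, bring this to $\tO(n^2)$; see \cite{CL} for a recent account. In the other direction, give all nontrivial sets value $2$, except for one hidden singleton and its complement, which get value $1$. Finding it takes $\Omega(n)$ queries.

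\subsubsection*{What goes wrong beyond graphs}
The graph algorithm samples a sparsifier, identifies all near-minimum cuts, and learns their edges. A general function has no edges, and its near-minimum cuts cannot be listed cheaply. Take the connectivity function of the uniform matroid of rank $r$ and make two elements parallel. The pair now ties with the singletons, yet finding it takes $\Omega(n^2/r^2)$ queries. An exact algorithm must therefore treat a tie differently from an arbitrarily small win.

\subsubsection*{Our result}
\begin{theorem}\label{thm:main}
Fix $C>0$. There is a randomized algorithm that, given a value oracle for a symmetric submodular $f:2^V\to\{0,1,\dots,n^C\}$, finds a minimizer with high probability using $n^{1+o(1)}$ queries.
\end{theorem}
The theorem concerns queries only. The algorithm enumerates superpolynomially many sets, and we make no claim about its running time.

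\subsection*{Techniques}
The proof has three parts.

First we build a spanning tree on $V$ with only $n^{o(1)}$ edges crossing a minimizer. Changes in marginal values play the role of edges. We sample them with shared randomness, so that wrong links concentrate on a few sample points. Contraction gets stuck only on a cluster of nearly identical pieces. In that case we move random pieces to the two ends of the ordering, which exposes the function at a much finer scale.

The tree leaves $2^{n^{o(1)}}$ candidate sets. The second part finds the best of them, given two vertices that it separates. At each scale we refute candidates with linear lower bounds, and we use uncrossing to certify that the survivors are nearly optimal. The only exception is a cycle-like structure, which is solved by a search in a Monge matrix.

The third part removes the need for the two vertices. Either the minimizer lies in a small predictable region, or its unpredictable part again lets us pass to a finer scale.

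\subsection{Related work}\label{sec:related}
For graphs, the bound of \cite{RSW} was extended to weighted graphs by Mukhopadhyay and Nanongkai \cite{MN} and improved to $O(n)$ for simple graphs in \cite{AEG}. Lee \cite{Lee} gives near-linear certificates and a deterministic $\tO(n^{3/2})$ algorithm. For hypergraphs, Chakrabarty and Liao \cite{CL} find connected components with $O(n)$ queries. General submodular minimization takes $O(n^2\log n)$ queries \cite{Jia,EN}. Near-linear bounds are known when the values are small \cite{CLSW,ALS} or the minimizer is sparse \cite{GJS}.

We borrow several ideas. A tree that the optimum rarely crosses is Karger's \cite{Kar}, and the Monge search follows \cite{MN}. Sampling from differences of greedy vectors comes from \cite{CLSW,ALS}. Our sampler is a form of consistent sampling \cite{KT,Cha}, and Claim~\ref{cl:split} adapts the standard argument that dense graphs contain highly connected pieces. Section~\ref{sec:structure} is a quantitative version of the cycle-or-star dichotomy for minimum cuts \cite{DKL,Cun}; see also \cite{Xu}. Apart from standard facts about greedy vectors, the proof is self-contained.

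\subsection*{Organization}
Section~\ref{sec:prelim} sets up flows and the sampler. Section~\ref{sec:tree} builds the tree, and Section~\ref{sec:st} solves the problem with two terminals. Section~\ref{sec:locate} removes the terminals and proves Theorem~\ref{thm:main}.

\subsection*{Discussion and Future Work}
We use the bound on the values to keep the number of scales constant, and we do not know how to handle arbitrary real values. Polynomial running time, a polylogarithmic overhead and a deterministic version all remain open. Symmetry is used in every part of the proof, so the theorem says nothing about general submodular minimization.

\section{Flows, contexts and shared samples}\label{sec:prelim}

We may assume $f(\emptyset)=0$. Let $\lambda$ be the value of a minimizer, and write $f(X\mid A)=f(A\cup X)-f(A)$. Fix a root vertex, and let $S^*$ be inclusion-minimal among the minimizers that avoid it. The \emph{sides} are $S^*$ and $V\sm S^*$. A set is \emph{pure} if it lies in one side. The algorithm outputs the best nontrivial set it has queried, so the analysis may assume that no minimizer has been queried yet. ``W.h.p.'' means with probability $1-n^{-c}$ for a large constant $c$, and $\|\cdot\|$ is the $\ell_1$ norm.

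Let $g$ be submodular on an ordered set $W$, and let $T_w$ be the set of predecessors of $w$. The \emph{greedy vector} $y_w=g(w\mid T_w)$ satisfies
\begin{equation}\label{eq:greedy}
g(W)-g(W\sm X)\le y(X)\le g(X)-g(\emptyset).
\end{equation}
Write $y[X]=g(\emptyset)+y(X)$. Let $Y$ be a random set with marginals $x$ and \emph{level sets} $Z_u=\{v:x_v>u\}$. If $W$ is sorted by decreasing $x$, then
\begin{equation}\label{eq:level}
\E\, y[Y]=\int_0^1 g(Z_u)\,du\le \E\, g(Y).
\end{equation}

A \emph{context} is a pair of disjoint sets $A,B$. It defines $W=V\sm(A\cup B)$ and, for $X\subseteq W$,
\[
g(X)=f(A\cup X),\qquad \kappa(X)=f(X\mid A)+f(X\mid B).
\]
The function $\kappa$ is symmetric and submodular on $W$, and $\kappa(X)$ is the length of the interval in \eqref{eq:greedy}. Put $\ks=\kappa(S^*\cap W)$. A side $S$ is \emph{free} if it avoids $A\cup B$. For nonempty $U\subseteq S$, submodularity then gives $f(U\mid A)-f(S\mid A)\ge f(U)-\lambda\ge0$, and likewise for $B$. Hence
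\begin{equation}\label{eq:free}
\kappa(U)\ge \ks+2(f(U)-\lambda).
\end{equation}

Given an order of $W$, the \emph{flow} of $U\subseteq W$ is the vector
\[
a_U(w)=g(w\mid T_w\sm U)-g(w\mid T_w\cup U)\ge 0\quad(w\notin U),\qquad a_U(w)=0\quad(w\in U).
\]
It has total $\kappa(U)$, and each prefix sum costs $O(1)$ queries. At vertices outside $U$ it is monotone in $U$.

\begin{lemma}\label{lem:account}
Let $M$ be an interval of the order. For $w\notin M$, let $\beta_M(w)$ be the flow at $w$ of the part of $M$ that lies on the side opposite to $w$. Then $\|\beta_M\|\le\ks$.
\end{lemma}
\begin{proof}
Write the order as $(P,M,P')$, and let $M_0=M\cap S^*$ and $M_1=M\sm S^*$. Pass from $(M_1,P,P',M_0)$ to $(P,M_1,M_0,P')$, then to $(P,M_0,M_1,P')$, and then to $(M_0,P,P',M_1)$. The middle step does not decrease $y(S^*\cap W)$, and the other two steps increase it by $\|\beta_M\|$ in total. By \eqref{eq:greedy}, it varies by at most $\ks$.
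\end{proof}

\begin{lemma}[Shared samples]\label{lem:sampler}
Fix $K=n^{\Omega(1)}$ and $1\le\Gamma\le n^{O(1)}$. There is a random set of \emph{marks} $(w,\tau)\in W\times\mathbb R_{>0}$ with the following property. Every integer vector $a\ge0$ with $\|a\|\le\Gamma$ has a set $H(a)$ of \emph{hits}, which are marks with $\tau\le a(w)$. It is computed from $O(K)$ prefix sums of $a$ in expectation, and for some $L=\log^{O(1)}n$:
\begin{enumerate}
\item[(a)] a region of area $x$ contains at most $Lx/\Gamma$ marks in expectation, and $\E|H(a)|\le1$;
\item[(b)] a region of area $x$ under the graph of $a$ contains a hit with probability at least $x/(L\Gamma)$;
\item[(c)] $\Pr[H(a)\ne H(a')]\le L\|a-a'\|/\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Build a $K$-ary tree of intervals on $W$, of constant depth $d$. Draw $\xi\in[0,1)$ uniformly, and let $\langle x\rangle$ be the least number $2^{j+\xi}\ge x$ with $j$ an integer. A \emph{profile} is a sequence $\langle\Gamma\rangle=q_0\ge q_1\ge\dots\ge q_d\ge1$ of such numbers. There are $\log^{O(1)}n$ profiles.

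For each node at depth $i\ge1$ and each prefix $(q_0,\dots,q_i)$, toss a coin with success probability $q_i/q_{i-1}$. A node is \emph{alive} for a prefix if all coins along its path succeed, which has probability $q_i/q_0$. Each leaf $w$ that is alive for a profile gets a mark with $\tau$ uniform in $(0,q_d]$. The marks of one profile thus have density at most $1/q_0$. A mark is a hit of $a$ if $\tau\le a(w)$ and $q_i=\langle a(I_i)\rangle$ for each ancestor $I_i$ of $w$, $1\le i\le d$. Hits have density exactly $1/q_0$ under the graph of $a$, which gives (a). A top-down search meets at most $2$ live nodes per level in expectation.

Given a hit at $w$, the expected number of hits branching off at $I_i$ is at most $a(I_i)/q_i\le1$. So the number $N$ of hits in a region satisfies $\E N^2\le(d+1)\E N$, which gives (b).

A hit of $a$ is a hit of $a'$ unless $\tau>a'(w)$ or $\langle a(I)\rangle\neq\langle a'(I)\rangle$ at some ancestor $I$. The latter has probability at most $2|a(I)-a'(I)|/a(I)$ over $\xi$. Summing over the nodes of each level gives (c).
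\end{proof}

\section{A spanning tree that the minimizer rarely crosses}\label{sec:tree}

\begin{theorem}\label{thm:tree}
For every small constant $\gamma>0$, we can use $n^{1+O(\gamma)}$ queries to produce a spanning tree on $V$ such that, with probability $n^{-o(1)}$, either a minimizer has been queried or at most $n^{O(\sqrt\gamma)}$ tree edges cross $S^*$.
\end{theorem}

Constants in exponents are independent of $\gamma$; other constants may depend on it. Set
\[
K=n^\gamma,\quad \eps=K^{-4},\quad r=K^{16},\quad k=K^{22},\quad \rho=n^{-\sqrt\gamma},\quad \ell=n^{c\sqrt\gamma},
\]
where $c$ is a large absolute constant.

A \emph{state} consists of a partition of $V$ into \emph{cells}, a context, and a set $X$ of \emph{working} cells contained in $W$. Each cell has a spanning tree and a representative vertex. To \emph{join} a sequence of cells is to merge them by a path through their representatives. The state is \emph{valid} if $A\cup B$ is pure and at most $\ell/2$ cells are impure. Let $\Gamma$ be the least power of two that is at least $\max(1,\ks)$. The algorithm guesses it.

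Draw a random order $\omega$ of $W$ as follows. Each working cell gets an independent uniform \emph{time} in $[0,1]$, and all other vertices get time $1/2$. Ties are broken in a fixed way. Let $M$ be the set of vertices with time in $[\eps,1-\eps]$.

A \emph{point} is a triple $(\omega,w,\tau)$. It is \emph{central} if $w\in M$ and \emph{outer} otherwise. Let $\mu$ denote expected area, and define
\[
\cR_U=\{U\subseteq M,\ 0<\tau\le a_U(w)\},\qquad \cB=\{w\notin M,\ 0<\tau\le\beta_M(w)\}.
\]
Then $\mu(\cR_U)=(1-2\eps)\kappa(U)$, and $\mu(\cB)\le\ks$ by Lemma~\ref{lem:account}. A point of $\cR_U$ is \emph{wrong} for a pure cell $U$ if $w$ is on the other side. A point shared by pure cells on opposite sides is wrong for one of them. By monotonicity, wrong outer points lie in $\cB$, and wrong central points lie in a set of measure $2\ks$.

A working cell is \emph{good} if it is pure and its wrong central points have measure at most $\rho\Gamma$. Otherwise it is \emph{bad}. Put
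\[
D(U)=\mu(\cR_U\triangle\cB)+|\kappa(U)-\ks|,
\]
and call a pure working cell \emph{stuck} if $D(U)\le200\eps\Gamma$.

\begin{lemma}\label{lem:good}
At most $2/(\eps\rho^2)$ pure working cells are bad.
\end{lemma}
\begin{proof}
Let $G=y(S^*\cap W)$, which has variance at most $\Gamma^2$. Let $\psi_U$ be $1$ if $U$ has time below $\eps$, $-1$ if it has time above $1-\eps$, and $0$ otherwise. Moving a pure cell $U$ earlier changes $G$ monotonically, by its flow to the opposite-side vertices that it passes. So $|\E\,G\psi_U|\ge\eps\rho\Gamma$ if $U$ is pure and bad. The $\psi_U$ are orthogonal, with mean $0$ and second moment $2\eps$. Bessel's inequality gives the bound.
\end{proof}

The next three lemmas assume a valid state with $|X|\le m$ and $m>\ell^5$, and we write $z=m/K$. They are proved in Sections~\ref{sec:group}--\ref{sec:finer}.

\begin{lemma}[Grouping]\label{lem:group}
With $|X|K^{O(1)}$ expected queries we can merge some cells and then arrange the remaining working cells in $O(z)$ ordered groups. With probability $1-o(1)$:
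\begin{enumerate}
\item[(a)] the merges add at most $k$ impure cells and $\ell^{O(1)}$ edges crossing $S^*$;
\item[(b)] if bad and stuck cells are deleted, the groups have at most $n^{c_0\sqrt\gamma}$ changes of side in total, where $c_0$ does not depend on $c$.
\end{enumerate}
\end{lemma}

From here on, ``good'' and ``stuck'' refer to the working set after these merges.

\begin{lemma}[Clusters]\label{lem:cluster}
With $|X|K^{O(1)}$ expected queries we can choose at most $z\log n$ disjoint \emph{clusters} of working cells so that, with probability $n^{-o(1)}$, one of the following holds.
\begin{enumerate}
\item[(a)] There are no clusters and at most $K$ stuck cells.
\item[(b)] One \emph{active} cluster contains all stuck cells, and all its cells have $D(U)\le n^{o(1)}\eps\Gamma$. In every other cluster the good cells lie on one side.
\end{enumerate}
\end{lemma}

\begin{lemma}[A finer scale]\label{lem:finer}
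Suppose the active cluster has more than $\ell$ pure cells on each side, and none of them is a minimizer. Suppose that on its minority side it contains at least a $1/K$ fraction of the pure working cells. Then we can draw a new context, containing at most $z$ working cells, which with probability $n^{-o(1)}$ is pure and reduces $\ks\ge1$ by a factor $K$.
\end{lemma}

\begin{algorithm}[Building the tree]\label{alg:tree}
An \emph{epoch} on $m$ cells begins with the empty context and all cells working. If $m\le\ell^5$, join all cells. Otherwise each call in the epoch proceeds as follows.
\begin{enumerate}
\item Guess $\Gamma$, apply Lemma~\ref{lem:group}, and query $f$ on every working cell.
\item Apply Lemma~\ref{lem:cluster}. Remove the clustered cells from their groups, and join each group.
\item Order each cluster by a depth-first traversal of the tree returned by a \emph{side call}. In that call its cells are kept separate and the other clusters are joined in arbitrary order.
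\begin{enumerate}
\item Clusters of at most $z$ cells are packed into bundles of at most $2z$ cells. Each bundle shares one side call, which begins a new epoch.
\item A larger cluster gets its own side call in the current epoch, with the cluster as the working set. A coin decides whether to keep the context or draw a new one by Lemma~\ref{lem:finer}. Cells in the new context stop working. Such calls are nested to depth at most $d=O(1/\gamma)$, and deeper clusters are ordered arbitrarily.
\end{enumerate}
\item Join each cluster in its order, and return the result of a new epoch on the resulting cells. This is the \emph{main call}.
\end{enumerate}
A call that exceeds the stated numbers of groups, clusters or context cells joins all cells arbitrarily.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Within an epoch, the working sets at one depth are disjoint and have more than $z$ cells each. So the epoch has $O(K)$ calls and makes $mK^{O(1)}$ queries in expectation. It begins $O(K)$ new epochs, each on $O(z\log n)$ cells. Epochs are therefore nested to constant depth, and the expected total is $nK^{O(1)}$. We stop at $K$ times this bound.

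The first call is \emph{relevant}. So is the main call of a relevant call, and so is its side call for the active cluster, provided that this cluster has more than $\ell$ pure cells on each side. Consider a relevant side call of type (b). If Lemma~\ref{lem:finer} applies, we want the coin to choose the new context, and $\ks$ drops by a factor $K$. Otherwise we want it to keep the context, and the number of pure working cells on one side drops by a factor $K$. These two numbers never grow within an epoch. Hence $d=O(1/\gamma)$ suffices, and there are $O(1)$ relevant calls. With probability $n^{-o(1)}$, all their guesses are right and the conclusions of the lemmas hold.

Joining a group or cluster that contains an impure cell does not increase the number of impure cells. So each relevant call adds at most $k+2/(\eps\rho^2)+n^{c_0\sqrt\gamma}+K+1$ of them. For large $c$, all relevant states are valid.

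Joining the groups and the inactive clusters adds $O(\ell)$ crossing edges. The same holds for an active cluster with at most $\ell$ pure cells on some side. For any other active cluster, the path has at most twice as many crossing edges as the tree returned by its side call. There are $O(1)$ relevant calls, so the final tree has $\ell^{O(1)}$ crossing edges.
\end{proof}

\subsection{Grouping the cells}\label{sec:group}

Consider items, each of which touches a set of points. Fix $k'$ and $h\ge1$. A group of items is \emph{narrow} if it touches fewer than $k'+h/2$ points. It is \emph{rigid} if the following holds: whenever all but at most $\ell$ of its items are 2-colored, with at most $k'$ points touched by both colors, some color has fewer than $h$ points of its own.

\begin{claim}\label{cl:split}
Items that touch $N$ points in total can be partitioned into $O(\ell(1+N/h))$ groups, each narrow or rigid.
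\end{claim}
\begin{proof}
Split any other group along a violating coloring, and make the uncolored items singletons, which are rigid. If the group touches $N$ points and its two parts touch $N_1$ and $N_2$, then $N_1+N_2\le N+k'$ and $N_1,N_2\le N-h$. By induction, a group that is not narrow undergoes at most $4(N-k')/h-1$ splits.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:group}]
Sort the working cells into $O(\eps^{-1}\log n)$ classes by $\kappa(U)$, using intervals of width $\eps\Gamma$ up to $\Gamma$ and of ratio $1+\eps$ beyond. For a class with upper end $\hat\lambda$, put $\Gamma'=\max(\Gamma,\hat\lambda)$.

\emph{Merging.} A \emph{round} makes $r$ independent repetitions for each class. A repetition draws $\omega$, draws marks with parameter $\Gamma'$, and computes the hits of each cell $U\subseteq M$ of the class. A mark is \emph{light} if at most $\ell^4$ cells hit it. It is \emph{dead} if it is wrong for a pure cell that hits it.

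Suppose more than $z$ cells have a light hit. Each of them picks one, say at $w$, and is merged with the cell of $w$ by an edge from its representative to $w$. We omit edges that close a cycle. A cell that merges with a non-working cell stops working. Then a new round begins. There are at most $2K+1$ rounds.

By Lemma~\ref{lem:sampler}(a) and Markov's inequality, with probability $1-o(1)$ there are at most $k=rK^6$ dead marks over all rounds. All wrong links through one mark end in the same cell, and there are at most $\ell^4$ of them. Each impure cell makes at most one link per round. This proves (a). By Lemma~\ref{lem:good}, at most $\ell$ cells are bad.

In the last round, the cells with a light hit become singleton groups. With probability $1-o(1)$, the other cells hit at most $rm\log n/\ell^4$ marks. We group each class separately. If $\hat\lambda<\ks$, then by \eqref{eq:free} the pure cells of the class lie on one side, and any grouping will do. So assume $\hat\lambda\ge\ks$. By sampling, we declare each cell \emph{central} or \emph{outer}, so that its central points have measure at least $\eps\Gamma'$ in the first case and at most $2\eps\Gamma'$ in the second.

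\emph{Central cells.} Let $j=O(1/\sqrt\gamma)$ be a large odd number. The \emph{address} of a central cell consists of one central hit from each of the first $j$ repetitions that have one; these exist w.h.p. For a good cell, a repetition has a wrong central hit with probability at most $L\rho$, and $rL\rho\le\sqrt\rho$. So w.h.p.\ every good cell lies on the same side as the majority of the vertices in its address.

Apply Claim~\ref{cl:split} to the distinct addresses, with $k'=k$ and $h=1$. Split each narrow group into its at most $k^j$ addresses. List each group so that cells with equal addresses are consecutive. Color the addresses of good cells by side. Marks touched by both colors are dead, so in a rigid group the addresses of one color consist of dead marks only. There are at most $k^j$ such addresses, and they cause at most $2k^j=n^{O(\sqrt\gamma)}$ changes of side.

\emph{Outer cells.} For outer cells we use only outer points. Suppose an outer cell $U$ is good and not stuck. Then its outer points outside $\cB$ have measure at least $24\eps\Gamma'$. Indeed, otherwise $\mu(\cR_U\sm\cB)\le26\eps\Gamma'$; together with $\kappa(U)\ge\ks-\eps\Gamma'$, this forces $\Gamma'\le2\Gamma$ and $D(U)\le200\eps\Gamma$. So w.h.p.\ $U$ has a hit outside $\cB$, and no good cell on the other side shares that hit. Apply Claim~\ref{cl:split} with $k'=k$ and $h=1$. In each rigid group, the good cells that are not stuck lie on one side.

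It remains to subdivide a narrow group, which hits at most $k$ marks. Let $t=K^{11}$. Consider any sequence of $t$ cells, each of which has outer points of measure at least $\eps\Gamma'$ not covered by the earlier cells. By Lemma~\ref{lem:sampler}(b) and a Chernoff bound, these cells hit at least $rt\eps/(2L)>k$ marks, except with probability $e^{-\Omega(r\eps/L)}\le n^{-2t}$. By a union bound, w.h.p.\ no narrow group contains such a sequence. Hence a greedy choice, guided by sampling, finds fewer than $t$ cells of the group that cover every cell's outer points up to measure $2\eps\Gamma'$.

Draw a fresh Poisson process of intensity $\nu/\Gamma'$, with $\nu=K^9$, on the union of the outer points of these cells. Test each point against each cell of the group, at $O(1)$ queries per test. Put $k'=\nu(\hat\lambda/\Gamma'+\eps)$ and $h=20\eps\nu$. W.h.p.\ the following all hold:
\begin{itemize}
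\item at most $k'$ points lie in $\cB$;
\item every cell touches at least $k'-9\eps\nu$ points;
\item every good cell that is not stuck touches at least $h$ points outside $\cB$.
\end{itemize}
Apply Claim~\ref{cl:split} with these parameters, and color the good cells by side. In a rigid subgroup, some color has fewer than $h$ points of its own. The same holds in a narrow subgroup, by the second property. By the third property, all cells of that color are stuck. This proves (b).

The number of groups is at most $z+\ell^3(1+rm\log n/\ell^4)=O(z)$.
\end{proof}

\subsection{Finding the stuck cells}

\begin{proof}[Proof of Lemma~\ref{lem:cluster}]
With probability $1/2$ choose no clusters. This handles the case of at most $K$ stuck cells, so assume there are more.

Consider only the cells with $\kappa(U)\le2\Gamma$, and let $d(U,U')=\mu(\cR_U\triangle\cR_{U'})/\Gamma$. Make $r$ repetitions with parameter $2\Gamma$. Let $\hat d(U,U')$ be the fraction of repetitions in which the two cells have different hits. This is a pseudometric, and by Lemma~\ref{lem:sampler}, w.h.p.
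\[
d/(4L)-\eps\le\hat d\le Ld+\eps
\]
for all pairs.

Suppose $U$ and $U'$ are good cells on opposite sides, with $U$ on a free side. Outside $\cB$ they share only wrong central points. So $\mu(\cR_U\sm\cB)\le(d(U,U')+2\rho)\Gamma$. Since $\kappa(U)\ge\ks$, it follows that
\begin{equation}\label{eq:twins}
D(U)=O(d(U,U')+\eps)\,\Gamma.
\end{equation}

Fix a stuck cell $U^*$, and put $x_i=\eps L^{4i+2}$. Let $N_i$ be the number of cells within $\hat d$-distance $x_i$ of $U^*$. All stuck cells are counted in $N_0$. Some $i\le\sqrt{\log n}+1$ has $N_{i+1}\le2^{\sqrt{\log n}}N_i$, and then $x_i=n^{o(1)}\eps$. Guess $i$, and guess a power of two $q\le1/K$ within a factor $2$ of $1/N_{i+1}$. Make each cell a \emph{center} with probability $q$. Assign each cell within distance $2x_i$ of some center to the cluster of one such center.

With probability $n^{-o(1)}$, there are at most $z\log n$ centers, exactly one center is within $x_{i+1}$ of $U^*$, and that center is within $x_i$. Its cluster then contains all stuck cells, and each of its members has $D(U)\le D(U^*)+3d(U,U^*)\Gamma\le n^{o(1)}\eps\Gamma$. If another cluster had good cells on both sides, \eqref{eq:twins} would place its center within $O(L^2)x_i\le x_{i+1}$ of $U^*$, which is excluded.
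\end{proof}

\subsection{Passing to a finer scale}\label{sec:finer}

\begin{proof}[Proof of Lemma~\ref{lem:finer}]
Let $\delta=n^{o(1)}\eps\Gamma$ bound $D$ on the cluster. Its pure cells on a free side have $\kappa\ge\ks+2$ by \eqref{eq:free}. So $\delta\ge2$, and hence $\ks\ge\Gamma/2\ge1$.

Let $Y_1$ and $Y_0$ be the pure cells of the cluster on its majority and minority sides. Let $s$ be the number of working cells not contained in the majority side. Then $\ell<s\le(K+1)|Y_0|$. Guess a power of two $p\in(1/(20s),1/(10s)]$, and note that $p\le\eps$.

Draw $\omega$ and two random cells $P,P'$ of the cluster. Let $A'$ consist of $P$ and the cells with time below $p$. Let $B'$ consist of $P'$ and the cells with time above $1-p$. With probability at least $1/9$ we have $P,P'\in Y_1$, and we condition on this. For the analysis, draw $U,U'\in Y_0$ uniformly. With probability at least $3/4$, the set $A'\cup B'$ is pure, it contains at most $z$ cells, and $P,P',U,U'$ are distinct and lie in $M$.

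For a cell $Q$ of the cluster, let $F_Q(\omega)=\|a_Q-\beta_M\|$ if $Q\subseteq M$, and $0$ otherwise; here $\beta_M$ is zero on $M$. Then $\E F_Q\le\delta$ and $F_Q\le3\Gamma$. Let $\omega^Q$ be $\omega$ with the time of $Q$ redrawn uniformly from $[0,p]$. For uniform $Q\in Y_i$, the density of $\omega^Q$ with respect to $\omega$ is the number of cells of $Y_i$ with time below $p$, divided by $p|Y_i|$. Its second moment is at most $1+1/(p|Y_i|)=O(K)$. By Cauchy--Schwarz, every $F$-term below has expectation $O(\sqrt{K\Gamma\delta})$.

For $Z\subseteq M$, let $v(Z)$ be the restriction of $a_Z$ to the vertices with time in $[p,\eps)$. In the order $\omega^Q$, the corresponding restriction of the flow of $Z$ is $v(Q\cup Z)-v(Q)$. Hence
\begin{align*}
\|v(U\cup U')-v(U\cup P)\|&\le F_{U'}(\omega^U)+F_P(\omega^U),\\
\|v(P\cup P')-v(U\cup P)\|&\le F_{P'}(\omega^P)+F_U(\omega^P).
\end{align*}
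At each vertex, one of $v(U\cup U')$ and $v(P\cup P')$ is at most $\beta_M$. Also $v(P)$ is within $F_P(\omega)$ of $\beta_M$. So $\|v(U\cup P)-v(P)\|$ is at most the sum of these five terms.

This norm is the flow of $U$ to those vertices in the context $(A\cup A',B\cup B')$. The vertices with time in $(1-\eps,1-p]$ are handled symmetrically. The flow of $U$ into what remains of $M$ is, by submodularity, at most $a_U(M)\le F_U(\omega)$. Let $\kappa'$ be the function of this larger context. With constant probability, then, $\kappa'(U)=O(\sqrt{K\Gamma\delta})$.

Let $S_0\supseteq U$ be the minority side within $W$. Submodularity gives $\kappa(S_0)-\kappa'(S_0)\ge\kappa(U)-\kappa'(U)$. Therefore $\kappa'(S_0)\le\delta+\kappa'(U)=o(\Gamma/K)$. If $A\cup B$ lies on the majority side, this larger context is the one we want.

Otherwise the majority side $S$ is free, and we use $(A',B')$ alone. We guess which case holds. With $S'=S\sm(A'\cup B')$, dropping $A$ increases the value of the cut by
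\[
f(S'\mid A')-f(S'\mid A\cup A')\le f(A\mid P)-f(A\mid S)\le f(P\mid A)-f(S\mid A)\le\kappa(P)-\ks\le\delta .
\]
Dropping $B$ costs at most $\delta$ in the same way.
\end{proof}

\section{Exact minimization with two terminals}\label{sec:st}

From now on $V$ has a fixed \emph{line order}. Fix a small constant $\alpha>0$ and set $K=n^\alpha$. ``Few'' means $n^{o(1)}$, and a set is \emph{simple} if it is a union of few intervals of the line. We use two facts repeatedly.
\begin{itemize}
\item The number of intervals of a set is submodular. So by \eqref{eq:level}, the level sets of a random simple set are simple on average over the level.
\item There are $2^{n^{o(1)}}$ simple sets. So given prefix sums of $a\ge0$ in any order, $n^{o(1)}/\theta^2$ samples estimate $a(S)$ within $\theta\|a\|$ for all simple $S$, w.h.p.
\end{itemize}

\begin{theorem}\label{thm:st}
Let $f$ have $m\le n$ elements, and let $\cF$ be a family of simple sets that contain $s$ and avoid $t$. If $\cF$ contains a minimizer, then we find a minimizer w.h.p.\ using $mK^{O(1)}$ queries.
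\end{theorem}

The members of $\cF$ are \emph{candidates}. Our procedures may \emph{set aside} a small fraction of them for a later pass. If the hypothesis of a procedure fails, we stop it when it exceeds its bound on queries or on candidates set aside.

\begin{lemma}[Layering]\label{lem:layer}
Let $g\ge0$ be submodular on $m\le n$ elements, let $\delta>0$, and let $\eta=n^{-o(1)}$. Suppose all candidates are simple and have $g(S)\le2K\delta$. With $mK^{O(1)}$ queries, w.h.p.\ we can \emph{refute} some candidates, certifying $g(S)>\delta$, and set aside at most an $\eta$ fraction. Every other candidate $S$ receives a chain $T_1\subset\dots\subset T_q$ of few sets with $g(T_j)\le n^{o(1)}\delta$, such that $T_1\subseteq S\subseteq T_q$ and each \emph{layer} $T_{j+1}\sm T_j$ is inside $S$ or disjoint from it.
\end{lemma}

\begin{lemma}[Uncrossing]\label{lem:structure}
Suppose we know $b$ with $b\le\lambda\le b+\delta$. Suppose every candidate has such a chain, consisting of $s$--$t$ cuts with $f\le b+\delta$. With $mK^{O(1)}$ queries we can select candidates that all have $f(S)\le\lambda+n^{o(1)}\delta$. If some candidate is a minimizer, then it is selected or a minimizer is queried.
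\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:st}]
We describe a pass that sets aside at most half of $\cF$. W.h.p.\ it either queries a minimizer or sets aside a given minimizer $S^\circ\in\cF$. Few passes then suffice.

The pass maintains $f(S)\le\lambda+\Delta$ for all remaining candidates, starting from $\Delta=n^C$. Put $\delta=\Delta/K$ and $\eta=1/\log n$. Sort the vertices by their marginals over the remaining candidates, and compute the greedy vector $y$ of $X\mapsto f(X\cup\{s\})$. Let $\beta$ be the best value queried so far. By \eqref{eq:level}, $\E\,y[S]\ge\beta$. Also $y[S]\le f(S)\le\beta+\Delta$.

Discard the candidates with $y[S]\ge\beta$. If $S^\circ$ is among them, a minimizer has been queried. If they make up at least an $\eta/K$ fraction, sort again and repeat; this happens $K^{1+o(1)}$ times. Otherwise $\E(\beta-y[S])^+\le\eta\delta$. We set aside the candidates with $y[S]<\beta-\delta$, which are at most an $\eta$ fraction.

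If $S^\circ$ remains, then $b=\beta-\delta$ satisfies $b\le\lambda\le b+\delta$. If $\delta<1$, this gives $\beta=\lambda$. Otherwise apply Lemma~\ref{lem:layer} to $g(X)=f(X\cup\{s\})-b$, and then Lemma~\ref{lem:structure}. The new bound is $\Delta=n^{o(1)}\delta$. After $O(1/\alpha)$ steps we reach $\delta<1$.
\end{proof}

\subsection{Layering the candidates}

Call a set \emph{cheap} if we have certified $g\le n^{o(1)}\delta$ for it. Since $g\ge0$, it is subadditive over unions and intersections. So any formula of size $n^{o(1)}$ in $\cup$, $\cap$ and cheap simple sets is cheap and simple.

\begin{claim}\label{cl:clean}
Let $\eta'=n^{-o(1)}$ and $\delta\le\delta'\le n^{o(1)}\delta$. Suppose each candidate $S$ belongs to few \emph{groups}, and is represented in each by a simple set $Y$ with $g(Y)\le g(S)+\delta'$. For a group, let $O$ be the set of vertices that lie in more than an $\eta'/4$ fraction of its sets but not in all of them.

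With $K^{O(1)}(m+\sum(|O|+1))$ queries, we can refute some candidates and set aside others, at most $2\eta'$ times the number of memberships. Every group that still has a member then receives a cheap simple set. This set contains the intersection of the group's sets, and its other vertices lie in $O$.
\end{claim}
\begin{proof}
Close a group, and set aside its members, once fewer than an $\eta'$ fraction of them are unrefuted. These members stay in their other groups until the end. Below, expectations are over a uniform unrefuted membership in an open group. We write $x$ and $Z_u$ for the current marginals and level sets of that group.

Let $y$ be the greedy vector of a \emph{base order}, sorted by $\E\min(x,1/2)$. Then $\E\int_0^{1/2}y[Z_u]\,du$ is an integral of values of $g$, so it is nonnegative. By \eqref{eq:level}, $\E\int_0^{1/2}(g(Z_u)-y[Z_u])\,du=O(K\delta)$. For each group choose $u_0\in[1/4,1/2]$ minimizing $\sigma=g(Z_{u_0})-y[Z_{u_0}]$. Then $\E\sigma=O(K\delta)$.

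For each group, let $y'$ be the greedy vector of the order that lists $Z_{u_0}$ by decreasing $x$ and then the rest in base order. The vertices common to all sets come first and can be treated as one, so this initial part costs $|O|+1$ queries. On the rest, $y-y'$ is nonnegative and has total $\sigma$. So $y'[Z_u]\ge y[Z_u]$ for $u<u_0$, and $y'[Z_u]=g(Z_u)\ge y[Z_u]$ for $u\ge u_0$. Therefore
\[
\E\,y'[Y]\ge\E\int_{1/2}^1g(Z_u)\,du .
\]
By sampling from $y-y'$ we obtain lower bounds on all $y'[Y]$, accurate to $\sigma/K$. Refute $S$ if one of its lower bounds exceeds $\delta+\delta'$.

If this removes at least a $1/K$ fraction of the memberships, start again; that happens $K^{1+o(1)}$ times. Otherwise, since $y'[Y]\le g(Y)=O(K\delta)$, the displayed integral has mean $O(\delta')$. Set aside the members of the groups in which it exceeds $O(\delta'/\eta')$. Every other group has a cheap simple level set $Z_u$ with $u\ge1/2$.
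\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layer}]
Add two imaginary vertices, one belonging to every set and one to none. Few cheap simple sets have few atoms. List the atoms by decreasing number of sets that contain them. Each prefix is then a union of intersections, so the sets generate a chain of few cheap simple sets whose layers are the atoms. It therefore suffices to find, for each $S$, few cheap simple sets that separate every vertex of $S$ from every vertex outside it.

A \emph{task} of $S$ is a pair $(N,Y)$ of nested simple sets, where $N$ is cheap and $Y$ arises from $S$ by few unions and intersections with cheap sets. Its \emph{size} is $|N\triangle Y|$. We maintain few cheap sets and few tasks, such that the cheap sets together with the sets $Y$ achieve the separation. Each of the two steps below applies Claim~\ref{cl:clean} once, with $\eta'$ small enough to set aside $o(\eta)$ of the candidates.

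\emph{Block step.} Suppose $L\subseteq Y\subseteq G$, where the \emph{zone} $G\sm L$ comes from a given list. Cut the zone into at most $K$ consecutive blocks of at most $\lceil|G\sm L|/K\rceil$ vertices. Relative to $Y$, each block is full, empty or mixed. There are few mixed blocks, and few maximal runs of full or of empty blocks.

Put $Y$ into a group for each pair $(P,P')$, where $P$ is a maximal full run or $\emptyset$, and $P'$ is a maximal empty run or $\emptyset$. A zone has $O(K^4)$ groups. Claim~\ref{cl:clean} gives cheap sets $H_{P,P'}$ with $L\cup P\subseteq H_{P,P'}\subseteq G\sm P'$. The cheap set $N'=\bigcup_P\bigcap_{P'}H_{P,P'}$ differs from $Y$ only in mixed blocks. Replace $Y$ by the tasks $(N',Y\cup N')$ and $(N',Y\cap N')$. Their sizes are at most $n^{o(1)}|G\sm L|/K$.

We begin with a block step for $Y=S$, taking the whole ground set as the zone.

\emph{Zone step.} Suppose all tasks have size at most $\sigma$, where $\sigma\ge1$. We treat the tasks with $N\subseteq Y$; the others are symmetric under complementation. Decompose $Y\sm N$ into few dyadic intervals, and call those of length at least $\sigma/K$ \emph{long}. Form a group for each long interval $I$, consisting of the tasks that use it. There are $O(mK/\sigma)$ groups.

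Let $L_I$ be a cheap simple level set of the sets $N$ of this group, at a level in $[\eta'/16,\eta'/8]$. By \eqref{eq:level}, a random level works with constant probability. Note that $L_I\cap I=\emptyset$. Represent each task of the group by $Y\cup L_I$. A vertex outside $L_I$ that lies in more than an $\eta'/4$ fraction of these sets lies in $Y\sm N$ for at least an $\eta'/8$ fraction. So there are at most $8\sigma/\eta'$ such vertices. Claim~\ref{cl:clean} gives a cheap set $G_I\supseteq L_I\cup I$ whose zone $G_I\sm L_I$ has size at most $n^{o(1)}\sigma$.

For a task $(N,Y)$, take the chain generated by $N$ and its sets $L_I,G_I$. Two vertices separated by $Y$ but not by this chain lie in one layer outside $N$, possibly the top layer. If that layer lies in a zone, then $(Y\cap G_I)\cup L_I$ separates them, and we give this set to a block step. Otherwise the layer $T'\sm T$ misses all long intervals, and we create the task $(T,\,T\cup(Y\cap T'))$. All resulting tasks have size at most $n^{o(1)}\sigma/K$.

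The zones have total size $mK^{1+o(1)}$, so both steps cost $mK^{O(1)}$ queries. After $O(1/\alpha)$ iterations all tasks have size zero, and every $Y$ is cheap.
\end{proof}

\subsection{Uncrossing the layers}\label{sec:structure}

Let $e(X)=f(X)-\lambda$, with $e(\emptyset)=e(V)=0$. A query determines $e(X)$ within $\delta$. By submodularity and symmetry, $e(X)+e(Y)$ is an upper bound on
\begin{equation}\label{eq:uncross}
e(X\cup Y)\ \text{ if }X\cap Y\ne\emptyset,\qquad e(X\cap Y)\ \text{ if }X\cup Y\ne V,\qquad e(X\sm Y)\ \text{ if }Y\not\subseteq X.
\end{equation}
Call $X$ \emph{near} if $e(X)=O(\delta)$. All constants in this subsection are absolute. Each test uses a large enough constant, which depends only on the constants fixed before it. Two sets \emph{cross} if all four of their corners are nonempty.

A \emph{hub} is a partition of $V$ into nonempty parts $P_1,\dots,P_4$ all of whose unions are near. For a hub, define
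\[
X^{ij}=(X\cup P_i)\sm P_j,\qquad \phi(X)=\max_{i\ne j}e(X^{ij}).
\]
Call $X$ \emph{loose} if $\phi(X)=O(\delta)$. We write $\bar X=V\sm X$.

\begin{claim}\label{cl:hub}
\begin{enumerate}
\item[(a)] $\phi(\bar X)=\phi(X)$, \ $\phi(X\cap Y)\le\phi(X)+\phi(Y)$, \ and $e(X)\le4\phi(X)$.
\item[(b)] If $X$ is near, and $X$ and $\bar X$ each meet two parts, then $X$ is loose.
\item[(c)] If $X$ is near, lies in one part, and meets both a loose set $Y$ and $\bar Y$, then $X$ is loose.
\end{enumerate}
In particular, a near set that crosses a loose set is loose.
\end{claim}
\begin{proof}
We use \eqref{eq:uncross} throughout, and $i,j,k,l$ denote distinct indices.

(a) The first two statements are immediate. Next, $X\cup P_i=X^{ij}\cup X^{ik}$. Finally, $X=(X\cup P_i)\cap(X\cup P_{i'})$ for any two parts that avoid some vertex of $\bar X$.

(b) First, if a near set $Z$ meets two parts, then $Z\cup P_i$ is near. This is clear if $Z$ meets $P_i$. Otherwise say that $Z$ meets $P_j$ and $P_k$. If $P_l\subseteq Z$, take the union of $Z$ with $P_l\cup P_i$. If not, intersect $Z\cup P_j\cup P_i$ with $Z\cup P_k\cup P_i$.

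Thus $X\sm P_j$ and $\bar X\sm P_i$ are near. If $X\sm P_j$ meets $P_i$ or meets two parts, then $X^{ij}$ is near. The same conclusion holds if $\bar X\sm P_i$ meets $P_j$ or meets two parts. In the remaining case $X\sm P_j\subseteq P_k$ and $\bar X\sm P_i\subseteq P_l$, for one labeling of $k$ and $l$. Then $X^{ij}=P_i\cup P_k$.

(c) If $X$ lies in $P_i$ or $P_j$, then $X^{ij}=P_i$. Otherwise $X^{ij}=(X\cup Y^{ij})\cap(X\cup\bar Y^{ij})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
Let $\cN$ be the family of all sets in all the chains. For a candidate $S$, let $T_a$ be the last set of its chain contained in $S$, and let $T_c$ be the first that contains $S$. If $a=c$, then $S$ is near, and we select it. Otherwise the sets strictly between $T_a$ and $T_c$ cross $S$, and
\[
T_a=S\cap T_{a+1},\qquad T_c=S\cup T_{c-1}.
\]
By Claim~\ref{cl:hub}, if a minimizer $S$ is loose for a hub, then so are $T_a,\dots,T_c$. Conversely, if these sets are loose, then $e(S)\le n^{o(1)}\delta$.\emph{Testing a hub.} For a given hub we can classify all of $\cN$ with few queries. The sets covered by Claim~\ref{cl:hub}(b) are accepted. Sort the sets of $\cN$ that lie in the part containing $s$ by size. By Claim~\ref{cl:hub}(c), if one of them is loose then so is every later one. Binary search finds a set that fails the looseness test followed by one that passes, and we accept all sets after the failing one. The sets whose complement lies in the part containing $t$ are treated in the same way. With a suitable threshold, this accepts every set with $\phi$ below a given constant times $\delta$, and it accepts only loose sets.

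We select $S$ if one hub accepts all of $T_a,\dots,T_c$. It remains to construct $O(m)$ hubs such that a minimizer $S$ with $a\ne c$ is loose for one of them, or else is found directly.

\emph{Hubs from antichains.} Suppose there are vertices $w_1,w_2,w_3$ and six sets $X_{ij}\in\cN$ with $w_i\in X_{ij}$ and $w_j\notin X_{ij}$. Call such sets \emph{wide}. Put $L_i=X_{ij}\cap X_{ik}$ and $P_i=L_i\sm(L_j\cup L_k)$. Then
\[
P_i\cup P_j=(L_i\cup L_j)\sm(L_k\cup(L_i\cap L_j)).
\]
By \eqref{eq:uncross}, $P_1,P_2,P_3$ and the rest of $V$ form a hub. The rest contains $s$ and $t$, so the six sets are loose by Claim~\ref{cl:hub}(b). For each size of a wide set, keep one hub that involves a wide set of that size. Distinct $s$--$t$ cuts of equal size cross, so every wide set is loose for a kept hub.

If a set strictly between $T_a$ and $T_c$ is wide, then $S$ is loose for that hub. If $T_a$ is wide, then some wide set $H$ crosses it, and $H$ is loose for the same hub. The set $H$ crosses $S$ or $T_{a+1}$, since otherwise $H\subseteq S\cap T_{a+1}=T_a$. Again $S$ is loose. The case of $T_c$ is symmetric.

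\emph{The cyclic case.} Now suppose that none of $T_a,\dots,T_c$ is wide. The sets of $\cN$ that are not wide define a partial order on their atoms, in which those sets are ideals. It has no antichain of size three. Let $E_0\ni s,\,E_1,\dots,E_{q+1}\ni t$ be a linear extension, and put $C_i=E_0\cup\dots\cup E_i$. For $i\le q$, the ideal $C_i$ has at most two maximal atoms, and its complement has at most two minimal atoms. So $C_i$ is a union of at most two intersections of at most two sets of $\cN$, and it is near.

For $1\le i<q$, test whether $C_{i-1}\cup E_{i+1}$ is near, and call $i$ a \emph{swap} if it is. For each swap, test whether $C_{i-1},E_i,E_{i+1},\overline{C_{i+1}}$ is a hub, and keep it if so. Color $E_1,\dots,E_q$ with two colors, changing color exactly at the swaps. Consider the sets that consist of $E_0$, a prefix of the first color and a prefix of the second. By submodularity their values form a Monge matrix, whose row minima move monotonically. Divide and conquer finds its minimum with $O(m\log m)$ queries.

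The minimizer $S$ is a union of atoms. Let $E_{i_0}$ be the first atom outside $S$, and let $E_{i_1}$ be the last atom inside it. Consider $i_0\le i<i_1$.
\begin{itemize}
\item If only $E_{i+1}$ is in $S$, then $C_{i-1}\cup E_{i+1}=C_{i-1}\cup(S\cap C_{i+1})$ is near, so $i$ is a swap.
\item If only $E_i$ is in $S$, then $C_{i-1}\cup E_{i+1}=C_{i-1}\cup(C_{i+1}\sm S)$ is near, so $i$ is a swap.
\item If both are in $S$, then $E_i$, $E_{i+1}$ and their union have the form $(S\cap C_j)\sm C_{j'}$. If neither is, they have the form $C_j\sm(S\cup C_{j'})$. In both cases they are near by \eqref{eq:uncross}. So if $i$ is a swap, it yields a hub. Then $S$ is loose for that hub, because it crosses $C_i$.
\end{itemize}
Hence, unless $S$ is loose for a kept hub, the colors between $i_0$ and $i_1$ change exactly where membership in $S$ changes. In that case $S$ is an entry of the Monge matrix, and the search queries a minimizer.
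\end{proof}

\section{Removing the terminals}\label{sec:locate}

\begin{theorem}\label{thm:locate}
Given a line order in which $S^*$ is simple, we find a minimizer w.h.p.\ using $nK^{O(1)}$ queries.
\end{theorem}

Let $\cF$ be a family of nonempty sets that contains $S^*$. Its members avoid the root and have at most $h=n^{o(1)}$ intervals. As before, it suffices to give a pass that sets aside at most half of $\cF$, and that w.h.p.\ queries a minimizer or sets aside $S^*$. Put $\eps=K^{-3}$ and $\zeta=K^{-7}$, and let $\eta$ be a small inverse polylogarithm.

\subsection{Regions}
Repeatedly choose a \emph{terminal} $t$ that lies in the largest number of remaining candidates, and move those candidates to a family $\cF_t$. Divide the terminals into few classes, so that the sizes $|\cF_t|$ in a class lie in a range $[N,2N)$. We treat each class separately. Every vertex lies in fewer than $2N$ candidates of the class.

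Let $\zeta'=\eta\zeta/4$. Let $Z_t^+$ be a level set of the marginals of $\cF_t$, at a level in $[\zeta',2\zeta']$, with at most $h/\zeta'$ intervals. Every vertex lies in at most $2/\zeta'$ of these sets. For each $t$, contract the complement of $Z_t^+$, and apply Theorem~\ref{thm:st} to the candidates of $\cF_t$ that lie inside $Z_t^+$. This costs $nK^{O(1)}$ queries in total. From now on we may assume that $S^*\in\cF_{t^*}$ and $S^*\not\subseteq Z_{t^*}^+$.

If two intervals meet, one contains the left end of the other. So an average candidate meets at most $4h/\zeta'$ of the sets $Z_t^+$. Set aside the candidates that meet more than ten times this number. A \emph{trial} colors the terminals at random with $80h/\zeta'$ colors. If $S^*$ was not set aside, then with probability at least $1/2$ it is \emph{safe}: no other terminal of the color of $t^*$ has $Z_t^+$ meeting $S^*$.

For each color, the trial runs $O(1/\alpha)$ \emph{stages}, starting with the empty context and $\Gamma=2n^C$. The following lemma describes one stage.

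\begin{lemma}\label{lem:stage}
A stage makes $nK^{O(1)}$ queries, sets aside an $O(\eta)$ fraction of the candidates of its color, and outputs a new context. Suppose that $S^*$ is safe, avoids the current context, and has $\ks\le\Gamma$. Then with probability $\Omega(1/\log^2n)$, either $S^*$ is set aside, or it avoids the new context and has $\ks\le\Gamma/K$ there. If $\eps\Gamma<2$, then $S^*$ is set aside w.h.p.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:locate}]
By Lemma~\ref{lem:stage}, a trial sets aside $S^*$ with probability $1/\log^{O(1)}n$. Run polylogarithmically many trials, and choose $\eta$ small enough that at most half of $\cF$ is set aside in total.
\end{proof}

\subsection{One stage}
\begin{proof}[Proof of Lemma~\ref{lem:stage}]
Keep only the candidates that avoid the context, and put $\Delta=K\Gamma$. If a candidate has a chain as in Lemma~\ref{lem:layer} for the function $\kappa$, then $\kappa(S)\le2\sum_j\kappa(T_j)$. So $O(1/\alpha)$ applications of that lemma, with thresholds decreasing to $\Gamma$, leave only candidates with $\kappa(S)\le\Delta$. They do not refute $S^*$.

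\emph{Step 1: a source for each terminal.} Let $x$ and $Z_u$ be the marginals and level sets of the remaining candidates of $\cF_t$. If fewer than $\eta|\cF_t|$ remain, set them aside and drop $t$. Otherwise $Z_{\zeta/2}\subseteq Z_t^+$. By \eqref{eq:level}, $\int_0^1\kappa(Z_u)\,du\le\Delta$. Choose $u_0\in[\zeta/2,\zeta]$ with $\kappa(Z_{u_0})\le2\Delta/\zeta$.

Consider two orders of $W$. The first lists $Z_{u_0}$ by decreasing $x$, followed by the other vertices. The second lists the other vertices in the same way, followed by $Z_{u_0}$ in reverse. Let $d$ be the first greedy vector minus the second. Then $d(Z_u)=\kappa(Z_u)$ for $u\ge u_0$, and $d\le0$ outside $Z_{u_0}$. For $u_0\le u<1$, \eqref{eq:greedy} gives
\[
d(S\sm Z_u)\le\kappa(Z_u\cup S)-\kappa(Z_u)\le\Delta .
\]
For $S=S^*$ the middle expression is at most $0$, because $Z_u$ meets $S^*$ and $S^*$ is a minimizer. On the other hand, with $\Psi(u)=\int_\zeta^u\kappa(Z_v)\,dv$, for $u\ge\zeta$ we have
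\[
\E\,d(S\sm Z_u)\ge\Psi(u)-u\,\kappa(Z_u).
\]

If the right side exceeds $\zeta\Delta$ for some $u$, then a $\zeta/2$ fraction of the candidates have $d(S\sm Z_u)\ge\zeta\Delta/2$. We compute $d$ on $Z_{u_0}$ and estimate it elsewhere by sampling. We then discard the candidates for which $d(S\sm Z_u)$ is certifiably positive, and repeat.

Otherwise $(\Psi(u)-\zeta\Delta)/u$ is nondecreasing, so $\Psi(2\zeta)\le3\zeta\Delta$. We obtain a level set $Z_t\subseteq Z_t^+$ with $t\in Z_t$ and $\kappa(Z_t)\le3\Delta$, outside of which all marginals are at most $2\zeta$.

\emph{Step 2: little flow reaches the rest of $S^*$.} Let $Z$ be the union of the sets $Z_t$, and let $Z_{-t}$ be the union with $Z_t$ omitted. Put $R=W\sm Z$, and
\[
C=S^*\cap Z_{t^*},\qquad D=S^*\cap R,\qquad J=R\sm D .
\]
By safety $S^*=C\cup D$, and both $C$ and $D$ are nonempty. For an order of $R$ and a set $\Phi\subseteq Z$, let $y^\Phi_w=g(w\mid T_w\cup\Phi)$ for $w\in R$. Put $b=y^\emptyset-y^Z\ge0$. Since $f(C)>\lambda$ by the minimality of $S^*$, submodularity and symmetry give
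\begin{equation}\label{eq:sign}
\begin{aligned}
&y^\Phi(D)\le g(D\mid\Phi)\le-1&&\text{if }C\subseteq\Phi,\\
&y^\Phi(D)\ge g(D\mid J\cup\Phi)\ge1&&\text{if }C\cap\Phi=\emptyset .
\end{aligned}
\end{equation}
Let $b_t=(y^\emptyset-y^{Z_t})+(y^{Z_{-t}}-y^Z)$. Then \eqref{eq:sign} gives $2\le b(D)\le b_{t^*}(D)$.

Each of the two summands of $b_t$ is nonnegative and is dominated by a flow of $Z_t$. So $\|b_t\|\le6\Delta$, and $b_t(S\cap R)$ has mean at most $12\zeta\Delta$ over the remaining candidates of $\cF_t$. For each of the $O(K^2\log n)$ orders used in Step 3, we estimate $b_t(S\cap R)$ within $\eps\Gamma/4$. We set $S$ aside if the estimate exceeds $\eps\Gamma/2$. This affects at most an $\eta$ fraction of the candidates. If $\eps\Gamma<2$, it sets aside $S^*$. So we may assume that $b(D)\le\eps\Gamma$ in all these orders.

\emph{Step 3: contraction without errors.} Maintain a partition of $R$ into \emph{parts}, starting from singletons. Run $O(\log n)$ rounds. In each round draw $K^2$ orders, by giving the parts independent uniform times. For a part $U$ and $w\in R\sm U$, define
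\[
\phi^0_U(w)=g(w\mid T_w)-g(w\mid T_w\cup U),\qquad
\phi^1_U(w)=g(w\mid(T_w\sm U)\cup Z)-g(w\mid T_w\cup Z),
\]
and let both vanish on $U$. For each order, apply Lemma~\ref{lem:sampler} to these vectors, using for each vector the least parameter $2^j\Gamma$, $j\ge0$, that is at least its total. Merge $U$ with the part of $w$ whenever it has a hit $(w,\tau)$ with $\tau>b(w)$.

We claim that with probability $1-o(1)$, no part ever meets both $D$ and $J$. By \eqref{eq:sign}, the quantities $y^\emptyset(D)-g(D\mid J)$ and $g(D\mid Z)-y^Z(D)$ are both at most $b(D)$.
\begin{itemize}
\item For $U\subseteq J$ and $w\in D$, we have $\phi^i_U(w)\le\phi^i_J(w)$. The sums of these bounds over $D$, for $i=0,1$, are the two quantities above.
\item For $U\subseteq D$ and $w\in J$, the excess $\phi_U^i(w)-b(w)$ is at most $g(w\mid T_w\cup Z)-g(w\mid T_w\cup Z\cup D)$ if $i=0$, and at most $g(w\mid T_w\sm D)-g(w\mid T_w)$ if $i=1$. The sums of these bounds over $J$ are again the two quantities.
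\end{itemize}
So the harmful marks of one order lie in regions of total area at most $4\eps\Gamma$. Their expected number over all orders is $O(L\eps K^2\log n)=o(1)$.

Call a round \emph{quiet} if, for at least $99\%$ of the parts $U\subseteq D$,
\[
\Pr[\phi^0_U(D)+\phi^1_U(D)>\Gamma/(2K)]\le0.01 .
\]
For $U\subseteq D$, the vectors $\phi^i_U$ put mass at most $\ks\le\Gamma$ on $J$. So by Lemma~\ref{lem:sampler}(b), every part that violates this inequality is merged w.h.p. Hence each round that is not quiet reduces the number of parts in $D$ by a constant factor, and some round is quiet. Moreover, in every round we may assume $\Pr[b(D)>\eps\Gamma]\le10^{-4}$, since otherwise $S^*$ is set aside w.h.p.

\emph{Step 4: the new context.} Guess a quiet round, and let $q$ be its number of parts in $D$. Guess a power of two $\theta\in(1/(200q),1/(100q)]$. Draw fresh times for the parts of that round, and draw $\theta_0,\theta_1$ uniformly from $[0,\theta]$. Let $A'$ consist of the parts with time below $\theta_0$, and $B'$ of those with time above $1-\theta_1$. Output the context $(A\cup A',B\cup B')$, and let $\kappa'$ be its function.

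With probability at least $0.98$, no part of $D$ has time within $\theta$ of $0$ or $1$. Let $U$ be a uniformly random part of $D$. Let $b^0$ and $b^1$ be the vector $b$ for the orders in which $U$ is moved to time $\theta_0$ and to time $1-\theta_1$, respectively. On the event just described, each of these orders has density at most $1/(\theta q)\le200$ with respect to a random order. So with constant probability,
\[
\phi^0_U(D)+\phi^1_U(D)\le\Gamma/(2K),\qquad b^0(D)\le\eps\Gamma,\qquad b^1(D)\le\eps\Gamma .
\]

In the new context, consider the flow of $U\cup C$ when $Z$ is placed last. Its mass outside $S^*$ is at most $\kappa'(S^*)$. Its value at $w\in D\sm U$ is at most $g(w\mid T_w\sm U)-g(w\mid T_w\cup U\cup Z)$. This equals $\phi^0_U(w)+b^0(w)$ if $w$ precedes $U$, and $\phi^1_U(w)+b^1(w)$ otherwise. Also, by submodularity and symmetry,
\[
\kappa'(U)+\kappa'(C)-\kappa'(U\cup C)\le b^0(U)+b^1(U).
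\]
By \eqref{eq:free}, both $\kappa'(U)$ and $\kappa'(C)$ are at least $\kappa'(S^*)$. Combining these bounds,
\[
\kappa'(S^*)\le\phi^0_U(D)+\phi^1_U(D)+b^0(D)+b^1(D)\le\Gamma/K. \qedhere
\]
\end{proof}

\subsection{Putting the parts together}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\gamma$ tend to zero slowly with $n$ in Theorem~\ref{thm:tree}. With $n^{1+o(1)}$ queries and with probability $n^{-o(1)}$, we either query a minimizer or obtain a tree with $n^{o(1)}$ edges crossing $S^*$. In a depth-first order of that tree, $S^*$ is simple. Apply Theorem~\ref{thm:locate}, letting $\alpha$ tend to zero slowly as well. Repeat everything $n^{o(1)}$ times, and output the best nontrivial set queried.
\end{proof}

\end{document}
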